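\documentclass[a4paper,USenglish,cleveref,thm-restate]{lipics-v2021}
\usepackage{amssymb,amsmath,xspace}

\newcommand{\NP}{$\mathsf{NP}$}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Prob}{\mathsf{Pr}}
\newcommand{\Exp}{\mathsf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\col}[1]{{#1}-\textsc{Coloring}\xspace}
\newcommand{\lcol}[1]{\textsc{List} {#1}-\textsc{Coloring}\xspace}

\title{Faster 3-coloring of circle graphs and string graphs}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Mathematics of computing~Graph coloring}
\keywords{3-coloring, circle graphs, book embeddings, string graphs, induced minors}
\nolinenumbers
\hideLIPIcs

\begin{document}
\maketitle

\begin{abstract}
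This paper concerns the \col{3} problem in intersection graphs of curves.
For circle graphs, i.e., intersection graphs of chords of a circle, the existence of a polynomial-time algorithm is a long-standing question.
An algorithm announced in 1992 turned out to be incorrect, and Ajaykrishnan, Ganian, Lokshtanov, and Surianarayanan recently obtained running time $n^{\Oh(\log n)}$.

We show that \col{3}, and even its list version, is polynomial-time solvable in circle graphs.
Consequently, one can decide in polynomial time whether a graph with a prescribed vertex order has a 3-page book embedding.

We also solve the problem in time $2^{\sqrt{n} \log^{\Oh(1)} n}$ in $n$-vertex string graphs and, more generally, in every class that excludes an induced minor.
This lowers the exponent from $n^{2/3}$ and matches the lower bound under the ETH, up to logarithmic factors in the exponent.

Both algorithms use separators that may be very large, but whose colors are forced by a few guesses.
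Both extend to weighted problems and to certain list homomorphism problems.
\end{abstract}

\section{Introduction}
A geometric representation often makes an \NP-hard graph problem easier, since the instance can be cut along a curve and the two sides can be treated separately.
This works well for sparse graphs, where some curve meets few objects.
In dense graphs every useful curve may meet a constant fraction of the objects, and for coloring problems we cannot afford to try all their colorings.

The basic example is the class of \emph{circle graphs}, the intersection graphs of chords of a circle.
Coloring them with $k$ colors is the same as distributing the edges of a graph with a fixed vertex order among $k$ pages of a book, so that no two edges on one page cross.
Garey, Johnson, Miller, and Papadimitriou~\cite{GJMP} proved in 1980 that computing the chromatic number of a circle graph is \NP-hard, and Unger~\cite{Unger88} showed hardness for every fixed $k \geq 4$.
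As \col{2} is easy, only $k=3$ is left.

Unger~\cite{Unger92} announced a polynomial-time algorithm for this case in an extended abstract.
The problem was later posed as open by Dujmovi\'c and Wood~\cite{DW} and by Eppstein~\cite{Eppstein}, and Bachmann, Rutter, and Stumpf~\cite{BRS} showed that Unger's algorithm is incorrect.
The fastest algorithm that we know of is the following.

\begin{theorem}[Ajaykrishnan, Ganian, Lokshtanov, Surianarayanan~\cite{AGLS}]\label{thm:AGLS}
On $n$-vertex circle graphs, \col{3} is solvable in time $n^{\Oh(\log n)}$.
\end{theorem}

Their proof divides the circle into four arcs.
The chords joining one pair of opposite arcs cross all chords joining the other pair, so one of these two families receives a single color.
Guessing the family and its color, and repeating this $\Oh(\log n)$ times, gives a balanced cut of the disk such that all chords crossing it are colored.
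Each of the $\Oh(\log n)$ levels of the resulting recursion multiplies the number of instances by a polynomial.

Much more general are \emph{string graphs}, the intersection graphs of arbitrary curves in the plane.
They include all planar graphs, so under the Exponential Time Hypothesis (ETH) they cannot be 3-colored in time $2^{o(\sqrt n)}$.
On the other hand, they exclude the 1-subdivision of $K_5$ as an induced minor, and this is enough for a subexponential algorithm.

\begin{theorem}[Bonnet, Rz\k{a}\.zewski~\cite{BR}; Korhonen, Lokshtanov~\cite{KL}]\label{thm:BR}
On $n$-vertex string graphs, and more generally on graphs that exclude a fixed induced minor, \col{3} is solvable in time $2^{n^{2/3}\log^{\Oh(1)} n}$.
\end{theorem}

The exponent $2/3$ is the break-even point of two strategies.
A vertex of degree above $n^{1/3}$ is good for branching.
If there is none, then the graph has $m \leq n^{4/3}$ edges, and thus a balanced separator of size $\Oh(\sqrt m) = \Oh(n^{2/3})$~\cite{Lee,KL}.
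This leaves a gap between $n^{1/2}$ and $n^{2/3}$, already for intersection graphs of segments.

D\k{e}bski, Piecyk, and Rz\k{a}\.zewski~\cite{DPR} got past a similar degree threshold in another class, the graphs of diameter 2.
Their idea is that guessing does more than shorten the lists of neighbors.
A vertex adjacent to two guessed vertices of different colors has its color \emph{forced}, and a random sample shows that a few guesses force enough vertices to dominate a constant fraction of the graph.
One step of our proof for string graphs uses a similar argument, with a different goal: the forced vertices should separate the graph instead of dominating it.

\subparagraph*{Our results.}
We work with \lcol{3}, where every vertex must receive a color from its own list, a subset of $\{1,2,3\}$.
In \cref{sec:circle} we settle the case of circle graphs.

\begin{restatable}{theorem}{circlethm}\label{thm:circle}
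On circle graphs, \lcol{3} is solvable in polynomial time.
\end{restatable}

\begin{corollary}
Given a graph and a linear order of its vertices, one can decide in polynomial time whether it has a 3-page book embedding with this order on the spine.
\end{corollary}

The proof starts with the branching step of~\cite{AGLS}, but we run it only on the original diagram and never inside a recursion.
It produces one catalog of polynomially many colored cuts.
The new ingredient is a splitting lemma.
For a fixed solution, call an arc of the circle \emph{good} if the rest of the circle can be cut off by three correctly colored cuts from the catalog.
These cuts are allowed to cross each other.
We prove that every good arc splits into two good arcs.
So three cuts are all that one ever has to remember, and dynamic programming over arcs applies.
The degree of the resulting polynomial is large, and we do not try to optimize it.

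\smallskip
In \cref{sec:string} we close the gap for string graphs, up to logarithmic factors in the exponent.
No geometric representation is needed.

\begin{restatable}{theorem}{stringthm}\label{thm:string}
For every fixed graph $F$, \lcol{3} is solvable in time $2^{\sqrt{n}\log^{\Oh(1)} n}$ on $n$-vertex graphs that exclude $F$ as an induced minor.
In particular, this holds for string graphs.
\end{restatable}

Here a \emph{bundle} is a single vertex, or a common neighborhood of $\Oh(\log n)$ vertices that is monochromatic in the solution.
A bundle can be guessed together with its color using $\Oh(\log^2 n)$ bits, however large it is.
We prove that for every proper 3-coloring:
\begin{description}
\item[($\star$)] some $\sqrt n \log^{\Oh(1)} n$ bundles together form a balanced separator.
\end{description}
The first step is a sampling and forcing argument in the spirit of~\cite{DPR}.
It shows that in every complete bipartite subgraph, a third of one side lies in a bundle.
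Then we follow the flow approach to separators.
If most pairs of vertices are joined by short paths, then these paths often touch.
This creates complete bipartite subgraphs, and hence a bundle that carries much of the flow.
We lengthen the vertices of such bundles so that many pairs become distant, and then cut the graph at random.

\smallskip
\cref{sec:ext} extends the algorithms to weights and list homomorphisms, and \cref{thm:circle} to polygon-circle graphs.

\section{Preliminaries}
We write $[k] := \{1,\ldots,k\}$, and logarithms are binary.
The open and closed neighborhoods of a vertex $v$ are $N(v)$ and $N[v]$.
We write $u \simeq v$ if $u \in N[v]$, and sums over $u \simeq v$ range over ordered pairs.
Two vertex sets $X,Y$ \emph{touch} if $u \simeq v$ for some $u \in X$ and $v \in Y$.
We say that $X$ is \emph{complete} to $Y$ if every vertex of $X$ is adjacent to every vertex of $Y$.
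For a real function $w$ on vertices we put $w(X) := \sum_{v \in X} w(v)$.

A graph $F$ is an \emph{induced minor} of $G$ if there are disjoint nonempty connected sets $X_a \subseteq V(G)$, for $a \in V(F)$, such that for distinct $a,b$ the sets $X_a$ and $X_b$ touch exactly when $ab \in E(F)$.

An instance of \lcol{3} is a pair $(G,L)$ with $L(v) \subseteq [3]$ for all $v$.
An \emph{$L$-coloring} is a proper coloring $\phi$ with $\phi(v) \in L(v)$ for all $v$.
Two partial colorings are \emph{compatible} if they coincide wherever both are defined.

\subparagraph{Forced colors.}
A vertex set is \emph{monochromatic} if it receives at most one color; this includes the empty set.
Our structural results use only the following well-known property of 3-colorings.

\begin{proposition}\label{prop:forced}
Let $\phi$ be a proper 3-coloring of a graph.
\begin{enumerate}[(a)]
\item If $\phi(u) \neq \phi(v)$, then $N(u) \cap N(v)$ is monochromatic.
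\item If $X$ is complete to $Y$, then $X$ or $Y$ is monochromatic.
\end{enumerate}
\end{proposition}
\begin{proof}
In (a), one color is left for the common neighbors.
For (b), if $X$ contains vertices $u,v$ of different colors, then $Y \subseteq N(u) \cap N(v)$ and (a) applies.
\end{proof}

\section{Coloring circle graphs}\label{sec:circle}
This section contains the proof of \cref{thm:circle}.
Let $G$ be a circle graph with $n \geq 2$ vertices.
A chord diagram of $G$ with $2n$ distinct endpoints can be computed in time $\Oh(n^2)$~\cite{Spinrad}.
We identify vertices with chords and let $\Pi$ be the cyclically ordered set of endpoints.

An \emph{arc} is a nonempty proper subset of $\Pi$ that consists of consecutive points.
The complement $\overline{A} := \Pi \setminus A$ of an arc $A$ is an arc.
For disjoint $X,Y \subseteq \Pi$, let $[X,Y]$ be the set of chords with one end in $X$ and the other in $Y$.
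The \emph{boundary} of an arc $A$ is $\partial A := [A,\overline{A}]$.
A \emph{labeled arc} is a pair $(A,\psi)$, where $A$ is an arc and $\psi \colon \partial A \to [3]$.
It \emph{agrees} with a coloring $\phi$ of $G$ if $\psi = \phi|_{\partial A}$.

If four disjoint arcs $Q_1,Q_2,Q_3,Q_4$ appear on the circle in this order, then $[Q_1,Q_3]$ is complete to $[Q_2,Q_4]$.
By \cref{prop:forced}, in every proper 3-coloring
\begin{equation}\label{eq:cross}
[Q_1,Q_3] \text{ or } [Q_2,Q_4] \text{ is monochromatic.}
\end{equation}

We first build the catalog.
Up to presentation, the branching in the next proof is that of Ajaykrishnan et al.~\cite{AGLS}.

\begin{lemma}\label{lem:catalog}
In time $\Oh(n^{11})$ one can compute a family $\cA_0$ of $\Oh(n^{9.17})$ labeled arcs with the following properties.
\begin{enumerate}[(i)]
\item If $(A,\psi) \in \cA_0$, then $(\overline A,\psi) \in \cA_0$.
\item Let $\phi$ be a proper 3-coloring of $G$, and let $Q_1,Q_2,Q_3,Q_4$ be a partition of $\Pi$ into arcs, in cyclic order.
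Then there are $i \in \{1,2\}$ and a member $(A,\psi)$ of $\cA_0$ that agrees with $\phi$, such that $Q_i \subseteq A$ and $Q_{i+2} \cap A = \emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each of the $\Oh(n^4)$ partitions $Q_1,\ldots,Q_4$ we run a branching procedure.
It works with triples $(X,Y,\psi)$, where $X,Y$ are disjoint arcs and $\psi \colon [X,Y] \to [3]$.
The points outside $X \cup Y$ form two \emph{gaps}, each of which is an arc or empty.
We start with six triples $(Q_i,Q_{i+2},\psi)$, where $i \in \{1,2\}$ and $\psi$ is constant.
While some gap $T$ is nonempty, we apply one of two rules.
\begin{enumerate}[{B}1]
\item If $|T| \geq 2$, split $T$ into arcs $T_X$ and $T_Y$ of size at most $\lceil |T|/2 \rceil$, with $T_X$ next to $X$ and $T_Y$ next to $Y$.
For each $a \in [3]$ create two branches.
In the first, color all of $[X,T_Y]$ with $a$ and add $T_Y$ to $Y$.
In the second, color all of $[T_X,Y]$ with $a$ and add $T_X$ to $X$.
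\item If $|T|=1$, then for each $a \in [3]$ create a branch in which $[X,T]$ is colored with $a$ and $T$ is added to $Y$.
\end{enumerate}
When both gaps are empty, we put $(X,\psi)$ and $(Y,\psi)$ into $\cA_0$. This gives (i).

For (ii), call a triple \emph{correct} if $\psi$ is a restriction of $\phi$.
By \eqref{eq:cross}, one of the initial triples is correct.
Rule B1 turns a correct triple into at least one correct triple, by \eqref{eq:cross} for the arcs $X,T_X,T_Y,Y$.
So does B2, since $[X,T]$ has at most one chord.
The arcs $X$ and $Y$ only grow, so a correct final triple gives (ii).

Each gap disappears after at most $\lceil \log 2n \rceil + 1$ steps, and a step has at most six branches.
Hence one partition yields $\Oh(6^{2\log n}) = \Oh(n^{5.17})$ triples, each computed in time $\Oh(n)$.
\end{proof}

We enlarge the catalog slightly.
Let $\cA$ consist of all labeled arcs $(A,\psi)$ such that
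\begin{itemize}
\item $A$ or $\overline A$ is a single point, or
\item there is $(A_0,\psi_0) \in \cA_0$ such that $|A \mathbin{\triangle} A_0| \leq 1$ and $\psi$ is compatible with $\psi_0$.
\end{itemize}
In the second case, each $A_0$ gives at most five arcs $A$, and $\partial A \setminus \partial A_0$ has at most one chord.
Thus $|\cA| = \Oh(n^{9.17})$.

Fix a proper 3-coloring $\phi$.
An arc $A$ is \emph{basic} if $(A,\phi|_{\partial A}) \in \cA_0$, and \emph{cheap} if $(A,\phi|_{\partial A}) \in \cA$.
By construction:
\begin{enumerate}[({C}1)]
\item single points are cheap, and the complement of a cheap arc is cheap;
\item basic arcs are cheap, and so is every arc obtained from a basic arc by adding or removing one point.
\end{enumerate}
An arc $A$ is \emph{good} if $\overline A$ is the union of at most three cheap arcs, which may overlap.
By (C1), single points and their complements are good.
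The next lemma is the step that leads from quasi-polynomial to polynomial time.

\begin{lemma}\label{lem:split}
Every good arc with at least two points is a disjoint union of two good arcs.
\end{lemma}

The picture to keep in mind has $A$ at the top of the circle and a chain of three cheap arcs below it.
\cref{lem:catalog} provides either a horizontal or a vertical cut.
A horizontal cut would let us enlarge the middle arc of the chain.
A vertical cut divides $A$, and on each side it replaces one of the outer arcs of the chain.

\begin{proof}[Proof of \cref{lem:split}]
Let $A$ be good with $|A| \geq 2$.

\subparagraph*{Case 1: $\overline A$ is the union of at most two cheap arcs.}
Let $x$ be the first point of $A$.
Then $\{x\}$ is good.
So is $A \setminus \{x\}$, because its complement is $\overline A \cup \{x\}$ and $\{x\}$ is cheap.

\subparagraph*{Case 2: three cheap arcs are needed.}
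View $\overline A$ as a linearly ordered set; the arcs contained in it are its intervals.
Write $\overline A = C_1 \cup C \cup C_2$ with cheap arcs, where $C_1$ contains the first point of $\overline A$ and $C_2$ contains the last one.
After replacing $C$ with a superset if necessary, we may assume that $C$ is inclusion-wise maximal among the cheap arcs contained in $\overline A$.

None of the three arcs contains another, as we are not in Case 1.
Hence $C$ contains neither the first nor the last point of $\overline A$.
So $\overline A$ is partitioned into three arcs $X,C,Y$, in this order.
The arc $C_2$ does not meet $X$, for otherwise it would contain $C$.
Therefore $X \subseteq C_1$, and symmetrically $Y \subseteq C_2$.

Apply \cref{lem:catalog}~(ii) to $(Q_1,Q_2,Q_3,Q_4) = (C,Y,A,X)$.
Suppose that it gives a basic arc that contains $C$ and avoids $A$.
By maximality, this arc equals $C$, so $C$ is basic.
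By (C2), the arc $C$ extended by the first point of $Y$ is cheap, which contradicts maximality.

So there is a basic arc $D$ with $Y \subseteq D$ and $X \cap D = \emptyset$.
If $D \cap A = \emptyset$, add to $D$ the point of $A$ next to $Y$.
If instead $A \subseteq D$, remove from $D$ the point of $A$ next to $X$.
In every case we now have a cheap arc $D$ that contains $Y$, avoids $X$, and contains some but not all points of $A$.
Thus $A_1 := A \setminus D$ and $A_2 := A \cap D$ are arcs, and
\[
\overline{A_1} = C_1 \cup C \cup D, \qquad \overline{A_2} = \overline D \cup C \cup C_2 .
\]
Since $\overline D$ is cheap by (C1), both $A_1$ and $A_2$ are good.
\end{proof}

It remains to turn the lemma into an algorithm.

\circlethm*
\begin{proof}
Let $(G,L)$ be an instance, and compute $\cA$.
A \emph{state} is a labeled arc $(A,\psi)$ for which there are $(C_1,\psi_1),(C_2,\psi_2),(C_3,\psi_3) \in \cA$, not necessarily distinct, such that $\overline A = C_1 \cup C_2 \cup C_3$ and $\psi$ is compatible with each $\psi_i$.
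A chord of $\partial A$ has one end in some $C_i$ and the other in $A$, so it belongs to $\partial C_i$.
Hence the three members of $\cA$ determine the state, and the set $\cS$ of states has at most $|\cA|^3$ elements.

For an arc $A$, let $V(A)$ be the set of chords with at least one end in $A$.
We \emph{accept} states in the order of increasing size of their arcs, according to two rules.
\begin{enumerate}[{A}1]
\item A state $(A,\psi)$ with $|A|=1$ is accepted if $\psi$ gives the unique chord of $\partial A$ a color from its list.
\item A state $(A,\psi)$ is accepted if there are accepted states $(A_1,\psi_1)$ and $(A_2,\psi_2)$ such that $A$ is the disjoint union of $A_1$ and $A_2$, the maps $\psi_1$ and $\psi_2$ are compatible, and $\psi_1 \cup \psi_2$ is a proper coloring of $G[\partial A_1 \cup \partial A_2]$ that extends $\psi$.
\end{enumerate}
We answer yes if some state with $|A| = 2n-1$ is accepted.

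\begin{claim}\label{clm:sound}
If $(A,\psi)$ is accepted, then $\psi$ extends to an $L$-coloring of $G[V(A)]$.
\end{claim}
\begin{claimproof}
This is clear for A1.
For A2, induction gives $L$-colorings $\phi_i$ of $G[V(A_i)]$ that extend $\psi_i$.
They are compatible, since $V(A_1) \cap V(A_2) = \partial A_1 \cap \partial A_2$.
Their union is defined on $V(A)$, respects the lists, and extends $\psi$.

Consider crossing chords $u,v \in V(A)$.
If both lie in one $V(A_i)$, then they have different colors.
Otherwise, say, $u$ has no end in $A_2$ and $v$ has no end in $A_1$.
A chord with both ends in an arc crosses only chords that have an end in this arc.
So $u \in \partial A_1$ and $v \in \partial A_2$, and their colors differ by the condition in A2.
\end{claimproof}

\begin{claim}\label{clm:complete}
Let $\phi$ be an $L$-coloring of $G$. For every arc $A$ that is good with respect to $\phi$, the pair $(A,\phi|_{\partial A})$ is an accepted state.
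\end{claim}
\begin{claimproof}
The pair is a state by the definition of a good arc.
If $|A|=1$, then A1 accepts it.
Otherwise split $A$ into good arcs $A_1$ and $A_2$ by \cref{lem:split}.
The states $(A_i,\phi|_{\partial A_i})$ are accepted by induction, and they satisfy the condition in A2.
\end{claimproof}

An arc $A$ with $2n-1$ points is good for every coloring and has $V(A) = V(G)$.
So the two claims show that the answer is correct, and the proof of \cref{clm:sound} constructs a coloring.
Each pair of states is examined once, in time $\Oh(n^2)$.
The total time is $\Oh(|\cA|^6 n^2) = \Oh(n^{58})$.
\end{proof}

\section{Coloring string graphs}\label{sec:string}
We now prove \cref{thm:string}.
We need three known results.
The first is stated in its sources for graphs with no induced subdivision of $F$, which is a weaker assumption than ours.

\begin{theorem}[Bourneuf, Buci\'c, Cook, Davies~\cite{BBCD}; Gir\~ao, Hunter~\cite{GH}]\label{thm:degree}
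For every graph $F$ there is a constant $c_F$ such that, for all $s \geq 2$, every graph with no induced minor $F$ and no subgraph $K_{s,s}$ has average degree at most $s^{c_F}$.
\end{theorem}

\begin{theorem}[{\cite{Bartal,CKR}; see also \cite[Lemma~3.1]{MN}}]\label{thm:partition}
For every metric space with $N \geq 2$ points and every $\Delta>0$ there is a random partition into parts of diameter at most $\Delta$, such that each closed ball of radius $\rho$ meets more than one part with probability $\Oh(\rho \log N/\Delta)$.
\end{theorem}

\begin{theorem}[Kakutani~\cite{Kakutani}]\label{thm:kakutani}
Let $\mathcal K$ be a nonempty compact convex subset of a Euclidean space.
Let $\Phi$ assign a nonempty convex subset of $\mathcal K$ to each point of $\mathcal K$, so that $\{(z,z') : z' \in \Phi(z)\}$ is closed.
Then $z \in \Phi(z)$ for some $z \in \mathcal K$.
\end{theorem}

We may assume that $F$ has no isolated vertices, since adding a universal vertex to $F$ only enlarges the class.
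Put $f := 3|E(F)|$.
Hidden constants in this section may depend on $F$.
Until the proof of \cref{thm:string}, we fix a connected graph $G=(V,E)$ with $n \geq 2$ vertices and no induced minor $F$, together with a proper 3-coloring $\phi$ of $G$.

Let $d := \lceil 2 \log n \rceil$.
A set is \emph{simple} if it is a single vertex or equals $\bigcap_{v \in S} N(v)$ for some $S \subseteq V$ with $1 \leq |S| \leq d$.
There are at most $n+n^d \leq n^{d+1}$ simple sets, and they do not depend on $\phi$.
A \emph{bundle} is a simple set that is monochromatic under $\phi$.

\begin{lemma}\label{lem:sample}
If $X$ is complete to a nonempty set $Y$, then some bundle contains $X$ or contains at least $|Y|/3$ vertices of $Y$.
\end{lemma}
\begin{proof}
Draw $d$ vertices of $Y$ uniformly and independently.
A vertex with fewer than $\frac23|Y|$ neighbors in $Y$ is adjacent to all of them with probability less than $(2/3)^d < 1/n$.
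So there is a sample whose common neighborhood $Q$ contains only vertices with at least $\frac23|Y|$ neighbors in $Y$.
The set $Q$ is simple and contains $X$, so we are done if it is monochromatic.
Otherwise it contains vertices $u,v$ of different colors.
Then $N(u) \cap N(v)$ is a bundle by \cref{prop:forced}, and it contains at least $|Y|/3$ vertices of $Y$.
\end{proof}

A second round of sampling gives a weighted statement.
Put
\[
t := \lceil (d+4)\log n \rceil + 1 \qquad\text{and}\qquad \kappa := (3t)^{c_F}+2,
\]
so that $\kappa$ is polylogarithmic in $n$.

\begin{lemma}\label{lem:weighted}
Let $U \subseteq V$ and let $w \colon U \to \mathbb{R}_{\geq 0}$ satisfy $w(U)>0$.
Then there are a vertex $z \in U$ and a bundle $Q$ such that
\[
w(N[z] \cap Q \cap U) \;\geq\; \frac{1}{\kappa\, w(U)} \sum_{u,v \in U,\; u \simeq v} w(u)w(v).
\]
\end{lemma}
\begin{proof}
Consider the at most $n^{d+2}$ sets $N[z] \cap Q \cap U$, where $z \in U$ and $Q$ is a bundle, and let $\beta$ be the largest of their weights.
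Single vertices of $U$ are among these sets, so $q(v) := w(v)/\beta$ is at most 1.
Let $R$ contain each $v \in U$ independently with probability $q(v)$.
Then $\Exp|R| = q(U) \geq 1$.

Each set under consideration has total $q$-weight at most 1.
So it contains $t$ or more vertices of $R$ with probability at most $1/t! \leq 2^{1-t} \leq n^{-d-4}$.
Hence, with probability at least $1-n^{-2}$, all these sets contain fewer than $t$ vertices of $R$.
In this event $G[R]$ has no subgraph $K_{3t,3t}$.
Indeed, \cref{lem:sample} would give a bundle $Q$ with at least $t$ vertices on one side, and we could take $z$ on the other side.

By \cref{thm:degree} we get $\Exp[2|E(G[R])|] \leq (3t)^{c_F} q(U) + n^{-2} \cdot n^2$. Therefore
\[
\sum_{u,v \in U,\; u \simeq v} q(u)q(v) = \Exp[2|E(G[R])|] + \sum_{v \in U} q(v)^2 \leq \kappa\, q(U).
\]
Multiplying by $\beta^2$ shows that the sum in the statement is at most $\kappa \beta\, w(U)$.
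\end{proof}

Next we introduce flows.
For $(a,b) \in V^2$, let $\cP_{ab}$ consist of the vertex sets of all $a$-$b$ paths, together with the empty set.
A \emph{routing} $\nu$ specifies a probability distribution $\nu_{ab}$ on each $\cP_{ab}$.
It defines a random set $P$: choose $a,b \in V$ uniformly and independently, and draw $P$ from $\nu_{ab}$.
The \emph{load} of a vertex $v$ is $p(v) := \Prob(v \in P)$, and the \emph{loss} of $\nu$ is $\Prob(P = \emptyset)$.
The argument for the following lemma comes from Korhonen and Lokshtanov~\cite{KL}; for string graphs the idea goes back to Matou\v{s}ek~\cite{Matousek}.

\begin{lemma}\label{lem:touch}
Every routing with loss at most $\frac{1}{2f}$ satisfies $\sum_{u \simeq v} p(u)p(v) \geq 1/f^2$.
\end{lemma}
\begin{proof}
Let $F'$ be obtained from $F$ by subdividing every edge twice, so $F'$ has $f$ edges. Orient them arbitrarily.
Map the vertices of $F'$ to $V$ uniformly and independently.
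Then, independently for each edge $e$ of $F'$, draw $P_e$ from the distribution given by the images of its ends.
With probability at least $1/2$, all sets $P_e$ are nonempty.
We claim that in this event $P_e$ and $P_{e'}$ touch for some edges $e,e'$ with no common end.

Suppose not.
For $a \in V(F)$, let $X_a$ be the union of the paths $P_e$ over the edges $e$ of $F'$ at $a$.
These sets are nonempty and connected, and no two of them touch.
For $ab \in E(F)$, consider the path assigned to the middle one of the three edges that replace $ab$.
It meets $X_a$ and $X_b$, and it touches no other $X_c$ and no path of another middle edge.
Take a minimal subpath from $X_a$ to $X_b$, and add its interior to $X_a$.
Doing so once for every edge of $F$ exhibits $F$ as an induced minor of $G$, a contradiction.

If $e$ and $e'$ have no common end, then $P_e$ and $P_{e'}$ are independent copies of $P$.
So they touch with probability at most $\sum_{u \simeq v} p(u)p(v)$.
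There are at most $f^2/2$ such pairs of edges, and the union bound finishes the proof.
\end{proof}

We can now state property ($\star$) precisely. Put $\gamma := \sqrt{1-\frac{1}{2f}} < 1$.

\begin{lemma}\label{lem:separator}
There is a constant $c$, depending only on $F$, for which the following holds.
There are $\Oh(\sqrt n \log^c n)$ bundles such that, after deleting their union from $G$, every component has at most $\gamma n$ vertices.
\end{lemma}

As in the method of Leighton and Rao~\cite{LR}, we look for vertex lengths that make many pairs distant.
We pay for length per bundle and not per vertex.
Chudnovsky, Ajaykrishnan, and Lokshtanov~\cite{CAL} use such a relaxation for sets of small independence number.
Our sets are independent, which causes a difficulty.
A random cut is unlikely to hit a bundle only if its vertices are close to each other, for instance because they share a short neighbor.
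But this neighbor may in turn be lengthened on account of another bundle.
We deal with this circular dependence by taking a fixed point in place of an optimal solution to a linear program.

\begin{proof}[Proof of \cref{lem:separator}]
Put $M := 16 f^2 d^2 \kappa \sqrt n$.
We assume that $n$ is large enough to have $M+1 \leq n$, as for bounded $n$ we can take all single vertices.

The \emph{scales} are the $d$ numbers $2^i/\sqrt n$ with $0 \leq i < d$.
An \emph{item} is a tuple $I = (B_I,z_I,\alpha_I,\tau_I)$, where $z_I \in V$, the set $B_I \subseteq N[z_I]$ is contained in a bundle, and $\alpha_I \leq \tau_I$ are scales.
Let $\mathcal K$ be the set of pairs $(x,\nu)$, where $\nu$ is a routing and $x$ is a probability distribution on the items and one extra symbol $\bot$.
Thus $\mathcal K$ is a product of finitely many simplices.
A pair $(x,\nu)$ determines the loads $p$, the \emph{lengths}
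\[
\ell(v) := \frac{1}{\sqrt n} + M \sum_{I :\, v \in B_I} x_I \frac{\alpha_I}{\tau_I},
\]
and the average path length $\lambda := \Exp[\ell(P)] = \sum_v p(v)\ell(v)$.
All of these are continuous in $(x,\nu)$, and $1/\sqrt n \leq \ell(v) \leq n$.

We declare the following options to be \emph{allowed} at $(x,\nu)$:
\begin{enumerate}[(1)]
\item a nonempty set $P \in \cP_{ab}$, if $\ell(P) \leq 1$;
\item the empty set in $\cP_{ab}$, if the pair $(a,b)$ is \emph{far}, which means that $\ell(P) \geq 1$ for every $a$-$b$ path $P$;
\item an item $I$, if $\ell(z_I) \leq 2\tau_I$, all $v \in B_I$ satisfy $\alpha_I \leq \ell(v) \leq 2\alpha_I$, and $p(B_I)\,\alpha_I/\tau_I \geq 2/M$;
\item the symbol $\bot$, if $\lambda \geq 2$ or the loss of $\nu$ is at least $\frac{1}{2f}$.
\end{enumerate}

\begin{claim}\label{clm:allowed}
At every $(x,\nu) \in \mathcal K$, either $\bot$ or some item is allowed.
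\end{claim}
\begin{claimproof}
Suppose that $\bot$ is not allowed.
Then $\lambda<2$ and \cref{lem:touch} applies.
The sets $V_\alpha := \{v : \alpha \leq \ell(v) < 2\alpha\}$, where $\alpha$ is a scale, partition $V$.
So there are scales $\sigma \leq \tau$ with
\[
\sum_{u \in V_\sigma,\; v \in V_\tau,\; u \simeq v} p(u)p(v) \geq \frac{1}{f^2d^2}.
\]
Let $U := V_\sigma \cup V_\tau$ and $w(v) := p(v)\ell(v)$ for $v \in U$.
Then $0 < w(U) \leq 2$ and
\[
\sum_{u,v \in U,\; u \simeq v} w(u)w(v) \geq \frac{\sigma\tau}{f^2d^2} \geq \frac{\tau}{f^2d^2\sqrt n} = \frac{16\kappa\tau}{M}.
\]
\cref{lem:weighted} gives $z \in U$ and a bundle $Q$ with $w(N[z] \cap Q \cap U) \geq 8\tau/M$.
For some $\alpha \in \{\sigma,\tau\}$, the set $B := N[z] \cap Q \cap V_\alpha$ has $w(B) \geq 4\tau/M$.
Since $w(B) \leq 2\alpha\, p(B)$ and $\ell(z) \leq 2\tau$, the item $(B,z,\alpha,\tau)$ is allowed.
\end{claimproof}

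\begin{claim}\label{clm:fixed}
There is $(x,\nu) \in \mathcal K$ at which every item $I$ with $x_I>0$ is allowed and at least $\frac{n^2}{2f}$ pairs in $V^2$ are far.
\end{claim}
\begin{claimproof}
Let $\Phi(x,\nu)$ consist of the points of $\mathcal K$ that give positive probability only to options allowed at $(x,\nu)$.
This set is convex.
It is nonempty by \cref{clm:allowed} and because every $\cP_{ab}$ has an allowed member.
Each option is allowed on a closed subset of $\mathcal K$, so the graph of $\Phi$ is closed.
By \cref{thm:kakutani} there is $(x,\nu) \in \Phi(x,\nu)$.

All paths used by $\nu$ are allowed, so $\lambda \leq 1$.
If $x_\bot = 0$, then (3) gives
\[
\lambda \geq M \sum_I x_I\, p(B_I) \frac{\alpha_I}{\tau_I} \geq 2,
\]
which is impossible.
So $\bot$ is allowed, and hence the loss is at least $\frac{1}{2f}$.
By (2), only far pairs contribute to the loss.
\end{claimproof}

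Fix $(x,\nu)$ as in \cref{clm:fixed}.
Define a metric on $V \cup E$ by joining each vertex $v$ to each incident edge with a link of length $\ell(v)/2$, and taking shortest-path distances.
This space has at most $n^2$ points.
Partition it according to \cref{thm:partition} with $\Delta = 1/4$.
Let $Z$ be the set of vertices that lie in a different part than one of their incident edges.

\begin{claim}\label{clm:balanced}
For every outcome, each component of $G-Z$ has at most $\gamma n$ vertices.
\end{claim}
\begin{claimproof}
A component $C$ lies in a single part, together with all edges incident to it.
Every vertex has an incident edge, so $\ell(a)/2 \leq 1/4$ for all $a \in C$.
Any $a,b \in C$ are at distance at most $1/4$.
Thus they are joined in $G$ by a path $P$ with $\ell(P) \leq 1/4 + \ell(a)/2 + \ell(b)/2 < 1$.
So no pair in $C^2$ is far, and $|C|^2 \leq (1-\frac{1}{2f})n^2$.
\end{claimproof}

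\begin{claim}\label{clm:cover}
For some outcome, $Z$ is covered by $\Oh(M \log^2 n)$ bundles.
\end{claim}
\begin{claimproof}
We only consider items with $x_I>0$, all of which satisfy (3).
Give $I$ the weight $y_I := M x_I/\tau_I$.
Call a vertex $v$ \emph{short} if $\ell(v) < 2/\sqrt n$, and \emph{long} otherwise.
For a long vertex $v$ we have
\[
\frac{\ell(v)}{2} \leq \ell(v) - \frac{1}{\sqrt n} = \sum_{I :\, v \in B_I} y_I \alpha_I \leq \ell(v) \sum_{I :\, v \in B_I} y_I .
\]
So the items with $v \in B_I$ have total weight at least $1/2$.

If $v \in Z$, then the ball of radius $\ell(v)/2$ around $v$ meets two parts.
Hence the expected number of short vertices in $Z$ is $\Oh(\sqrt n \log n)$.

Call an item $I$ \emph{hit} if $B_I \cap Z \neq \emptyset$.
Each $v \in B_I$ and all its incident edges are within distance $\ell(z_I)/2 + \ell(v) \leq 3\tau_I$ of $z_I$.
So $I$ is hit with probability $\Oh(\tau_I \log n)$.
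The total weight $W$ of hit items therefore has expectation $\sum_I y_I \cdot \Oh(\tau_I \log n) = \Oh(M \log n)$.

Fix an outcome in which the number of short vertices in $Z$ plus $W$ is $\Oh(M \log n)$.
Cover these short vertices one by one, and cover the long vertices of $Z$ greedily.
Each long vertex of $Z$ lies in hit items of total weight at least $1/2$.
By averaging, some set $B_I$ always contains at least a $\frac{1}{2W}$-fraction of those that are still uncovered.
So $\Oh(1+W \log n)$ sets $B_I$ suffice, and each of them lies in a bundle.
\end{claimproof}

The lemma follows from \cref{clm:balanced,clm:cover}, since deleting a superset of $Z$ can only make the components smaller.
\end{proof}

The algorithm never computes the lengths or the fixed point. It simply tries all candidates for the separator.

\stringthm*
\begin{proof}
Let $(G,L)$ be an instance.
Components are solved separately, and instances of bounded size are solved by brute force.
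So assume that $G$ is connected, and let $K = \Oh(\sqrt n \log^c n)$ be the bound from \cref{lem:separator}.

Enumerate all collections of at most $K$ simple sets, with one color chosen for each set.
Let $S$ be the union of the sets.
Keep the collection if the chosen colors define an $L$-coloring of $G[S]$ and every component of $G-S$ has at most $\gamma n$ vertices.
In this case, remove from the list of each vertex outside $S$ the colors of its neighbors in $S$, and solve the components of $G-S$ recursively.
They also exclude $F$ as an induced minor.
Answer yes if, for some collection, all components are colorable.

A positive answer comes with an $L$-coloring of $G$.
Conversely, if $\phi$ is an $L$-coloring, then the bundles from \cref{lem:separator}, colored according to $\phi$, lead to a positive answer.

There are at most $(3n^{d+1}+1)^K = 2^{\Oh(\sqrt n \log^{c+2} n)}$ collections.
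So the maximum running time $T(n)$ on connected graphs with at most $n$ vertices satisfies
\[
T(n) \leq 2^{\Oh(\sqrt n \log^{c+2} n)} \cdot T(\lfloor \gamma n \rfloor).
\]
The exponents along the recursion are bounded by a geometric series, and we obtain $T(n) = 2^{\Oh(\sqrt n \log^{c+2} n)}$.
\end{proof}

\section{Extensions of the algorithms}\label{sec:ext}
The proofs use little about colorings and chords, so they apply more widely.

\subsection{Weights and list homomorphisms}
Let $H$ be a fixed graph, possibly with loops, whose vertices we call colors.
In \textsc{Weighted} \lcol{$H$} we are given a graph $G$, lists $L(v) \subseteq V(H)$, and a rational cost for each pair of a vertex and a color.
The task is to find a cheapest map $\phi \colon V(G) \to V(H)$ that respects the lists and sends edges to edges.
Consider the following condition, which also appears in~\cite{DPR,OR}:
\begin{description}
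\item[(P)] no two distinct vertices of $H$ have two common neighbors.
\end{description}

\begin{theorem}\label{thm:hom}
If $H$ satisfies \textup{(P)}, then \textsc{Weighted} \lcol{$H$} is solvable
\begin{enumerate}
\item in polynomial time on circle graphs,
\item in time $2^{\sqrt n \log^{\Oh(1)} n}$ on $n$-vertex graphs that exclude a fixed induced minor, up to a factor polynomial in the size of the costs.
\end{enumerate}
\end{theorem}
\begin{proof}
By (P), \cref{prop:forced} holds for homomorphisms to $H$.
So \cref{lem:catalog,lem:split,lem:separator} hold for them too, except that a step in \cref{lem:catalog} now has at most $2|V(H)|$ branches.
This changes only the degree of the polynomial.

In the first algorithm we store with each accepted state $(A,\psi)$ the least cost of a coloring of $V(A)$ obtained by the rules.
Rule A2 adds the two stored costs and subtracts the cost of $\psi_1$ on $\partial A_1 \cap \partial A_2$.
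By the proof of \cref{clm:sound}, each stored value is attained.
By the proof of \cref{clm:complete}, for an optimal solution $\phi$ and a good arc $A$, the value at $(A,\phi|_{\partial A})$ is at most the cost of $\phi$ on $V(A)$.

In the second algorithm, a vertex outside $S$ keeps the colors that are adjacent in $H$ to the colors of all its neighbors in $S$.
We add the cost of $S$ to the optima of the components and take the best collection.
\end{proof}

For $H=K_3$ this covers \textsc{Independent Odd Cycle Transversal}.
For an edge with a loop at one end it covers \textsc{Max Weight Independent Set}.
The second part improves the exponent $n^{2/3}$ that Okrasa and Rz\k{a}\.zewski~\cite{OR} obtained for these problems in string graphs, and that Korhonen and Lokshtanov~\cite{KL} obtained for independent sets under an excluded induced minor.
For independent sets in string graphs given with a representation of polynomial size, the square-root bound is due to Marx and Pilipczuk~\cite{MP}.

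\subsection{Polygon-circle graphs}
A \emph{polygon-circle graph} is an intersection graph of convex polygons inscribed in a circle.
As usual, we assume that all corners are distinct and that each polygon has at least two of them.

\begin{theorem}
On polygon-circle graphs given with a representation, \lcol{3} is solvable in time polynomial in the number of corners.
\end{theorem}
\begin{proof}
We reject graphs that contain $K_4$.
Let $\Pi$ be the set of corners, and let $[X,Y]$ be the set of polygons with a corner in $X$ and a corner in $Y$.
Only \eqref{eq:cross} needs a replacement, because $R_1 := [Q_1,Q_3]$ and $R_2 := [Q_2,Q_4]$ may now intersect.
The set $R_1 \cap R_2$ is a clique, so it has at most three elements.
Moreover, $R_1 \setminus R_2$ is complete to $R_2 \setminus R_1$, so one of these two sets is monochromatic.
Hence there are at most $2 \cdot 3^4$ choices of $i \in \{1,2\}$ and a coloring of $R_i$, and every proper 3-coloring extends one of them.

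In \cref{lem:catalog} we branch over these choices at the start and in B1, and we discard branches that contradict earlier colors.
The depth is still logarithmic, so the catalog has polynomial size.
The rest of \cref{sec:circle} applies with corners in place of ends.
\end{proof}

Two questions about circle graphs seem natural.
The first is whether \col{3} has an algorithm with a running time of small degree.
The second is whether 3-colorings can be counted in polynomial time.
Our algorithm does not count them, since one coloring may be assembled from the catalog in many ways.

\begin{thebibliography}{99}
\bibitem{AGLS} Ajaykrishnan E S, R.~Ganian, D.~Lokshtanov, and V.~Surianarayanan. A quasi-polynomial time algorithm for 3-coloring circle graphs. In \emph{SOSA}, 2026.
\bibitem{BRS} P.~Bachmann, I.~Rutter, and P.~Stumpf. On 3-coloring circle graphs. \emph{J. Graph Algorithms Appl.}, 28, 2024.
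\bibitem{Bartal} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. In \emph{FOCS}, 1996.
\bibitem{BR} \'E.~Bonnet and P.~Rz\k{a}\.zewski. Optimality program in segment and string graphs. \emph{Algorithmica}, 81, 2019.
\bibitem{BBCD} R.~Bourneuf, M.~Buci\'c, L.~Cook, and J.~Davies. On polynomial degree-boundedness. \emph{Advances in Combinatorics}, 2024.
\bibitem{CKR} G.~C\u{a}linescu, H.~Karloff, and Y.~Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.}, 34, 2005.
\bibitem{CAL} M.~Chudnovsky, Ajaykrishnan E S, and D.~Lokshtanov. (Treewidth, clique)-boundedness and poly-logarithmic tree-independence. arXiv preprint, 2025.
\bibitem{DPR} M.~D\k{e}bski, M.~Piecyk, and P.~Rz\k{a}\.zewski. Faster 3-coloring of small-diameter graphs. arXiv:2104.13860, 2021.
\bibitem{DW} V.~Dujmovi\'c and D.~R. Wood. On linear layouts of graphs. \emph{Discrete Math. Theor. Comput. Sci.}, 6, 2004.
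\bibitem{Eppstein} D.~Eppstein. Three-colorable circle graphs and three-page book embeddings. Blog post, 2014.
\bibitem{GJMP} M.~R. Garey, D.~S. Johnson, G.~L. Miller, and C.~H. Papadimitriou. The complexity of coloring circular arcs and chords. \emph{SIAM J. Algebraic Discrete Methods}, 1, 1980.
\bibitem{GH} A.~Gir\~ao and Z.~Hunter. Induced subdivisions in $K_{s,s}$-free graphs with polynomial average degree. \emph{Int. Math. Res. Not.}, 2025.
\bibitem{Kakutani} S.~Kakutani. A generalization of Brouwer's fixed point theorem. \emph{Duke Math. J.}, 8, 1941.
\bibitem{KL} T.~Korhonen and D.~Lokshtanov. Induced-minor-free graphs: separators, subexponential algorithms, and improved hardness results. In \emph{SODA}, 2024.
\bibitem{Lee} J.~R. Lee. Separators in region intersection graphs. In \emph{ITCS}, 2017.
\bibitem{LR} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM}, 46, 1999.
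\bibitem{MP} D.~Marx and M.~Pilipczuk. Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams. In \emph{ESA}, 2015.
\bibitem{Matousek} J.~Matou\v{s}ek. Near-optimal separators in string graphs. \emph{Combin. Probab. Comput.}, 23, 2014.
\bibitem{MN} M.~Mendel and A.~Naor. Ramsey partitions and proximity data structures. \emph{J. Eur. Math. Soc.}, 9, 2007.
\bibitem{OR} K.~Okrasa and P.~Rz\k{a}\.zewski. Subexponential algorithms for variants of the homomorphism problem in string graphs. \emph{J. Comput. Syst. Sci.}, 109, 2020.
\bibitem{Spinrad} J.~Spinrad. Recognition of circle graphs. \emph{J. Algorithms}, 16, 1994.
\bibitem{Unger88} W.~Unger. On the $k$-colouring of circle-graphs. In \emph{STACS}, 1988.
\bibitem{Unger92} W.~Unger. The complexity of colouring circle graphs (extended abstract). In \emph{STACS}, 1992.
\end{thebibliography}
\end{document}
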